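\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\Bbar}{\overline{B}}
\newcommand{\Top}{\operatorname{Top}}
\newcommand{\Diff}{\operatorname{Diff}}
\newcommand{\Int}{\operatorname{Int}}
\newcommand{\hq}{/\!\!/}

\title[Mather--Thurston for measure-preserving homeomorphisms]{The Mather--Thurston Theorem for Measure-Preserving Homeomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The Mather--Thurston theorem describes the homology of a diffeomorphism group in terms of Haefliger's classifying space, and McDuff extended it to volume-preserving diffeomorphisms.
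We prove the theorem for measure-preserving homeomorphisms of compact manifolds of every dimension $n\ge2$, orientable or not.
We deduce that, when the boundary is non-empty, every topological bundle with trivialized boundary is bordant to a flat bundle with measure-preserving holonomy.
We also prove a Bott vanishing theorem without differentiability: in codimension two, the class of a non-atomic transverse measure of full support has square zero.
In particular, Tsuboi's Euler class obstruction holds for area-preserving homeomorphisms of the disk.
\end{abstract}

\maketitle

\section{Introduction}

An invariant measure restricts the ways in which a group can act on a manifold.
A basic example comes from the problem of extending an action from the boundary to the interior.
Tsuboi related the Calabi invariant to the Euler class and obtained the following obstruction.

\begin{thm}[\cite{Tsu00}]\label{Thm:Tsuboi}
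If an orientation-preserving action of a closed surface group on $S^1$ extends to an action on $D^2$ by area-preserving diffeomorphisms, then its Euler number is zero.
\end{thm}

Kim and Maruyama \cite{KM25} showed that on a non-orientable surface the flux homomorphism plays the role of the Calabi invariant here.
They also showed that the kernel of the flux is simple, so that there is no further invariant in degree one.
These results concern degrees one and two, and smooth maps.
One would like to describe all the homological invariants of measure-preserving actions, and to know which of them need differentiability.

Without a measure, such a description is given by the theorem of Mather and Thurston \cite{Thu74,Seg78,McD80}.
It identifies the homology of a group of diffeomorphisms or homeomorphisms, made discrete, with that of a space built from Haefliger's classifying space.
McDuff \cite{McD82,McD83a,McD83b} proved the analogue for volume-preserving diffeomorphisms in dimension $n\geq3$, and for the plane of infinite area.
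For measure-preserving homeomorphisms, the first homology has been studied in depth.
Fathi \cite{Fat80} showed that mass flow is the only invariant when $n\ge3$.
For $n=2$ this is false \cite{CGHS24}, and the Calabi invariant extends to homeomorphisms \cite{CGHMSS}.
In this paper, we prove the Mather--Thurston theorem for these groups in all degrees.

Throughout, $n\ge2$.
Let $M$ be a compact connected smooth $n$-manifold, possibly non-orientable and possibly with boundary.
Let $\mu$ be a \emph{good} measure on $M$: it is finite, has no atoms, has full support, and $\mu(\partial M)=0$.
Let $\cH(M)$ be the group of homeomorphisms that are the identity near $\partial M$, and $G(M)$ the subgroup preserving $\mu$.
We write $G^\delta(M)$ for $G(M)$ made discrete, and $\Bbar G(M)$ for the homotopy fibre of $BG^\delta(M)\to B\cH(M)$.

Let $\Gamma_n$ be the groupoid of germs of homeomorphisms of $\RR^n$ that preserve Lebesgue measure, and let $X_n$ be the homotopy fibre of $B\Gamma_n\to B\Top(n)$.
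Let $\cF^\flat(M;\partial M)$ be the space of lifts of the tangent microbundle $M\to B\Top(n)$ to $B\Gamma_n$ which agree near $\partial M$ with the lift defined by $\mu$.

\begin{thm}[Mather--Thurston theorem]\label{Thm:MT}
The $\cH(M)$-equivariant scanning map
\[
\Bbar G(M)\longrightarrow \cF^\flat(M;\partial M)
\]
induces an isomorphism on integral homology onto the path component that it hits.
\end{thm}

\begin{cor}\label{Cor:low}
The space $X_n$ is $(n-1)$-connected, $\pi_n(X_n)\cong\RR$, and
\[
H_*(G^\delta(D^n))\cong H_*(\Omega_0^nX_n).
\]
In particular, $\pi_{n+1}(X_n)=0$ for $n\geq3$, and $\pi_3(X_2)$ is the abelianization of $G^\delta(D^2)$.
\end{cor}

We give two applications.
The first says that, in the presence of a boundary, an invariant measure imposes no relation on characteristic classes in any degree.

\begin{thm}[Splitting]\label{Thm:split}
The map $B\Gamma_n\to B\Top(n)$ has a homotopy section.
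If $\partial M\neq\varnothing$, then $BG^\delta(M)\to B\cH(M)$ is split surjective on homology and on bordism.
Hence every topological $M$-bundle with trivialized boundary over a closed manifold is bordant to a flat bundle whose holonomy preserves $\mu$.
\end{thm}

For example, the cohomology of the mapping class group of a surface $\Sigma_{g,1}$ injects into that of $G^\delta(\Sigma_{g,1})$.
For diffeomorphisms, in contrast, the Miller--Morita--Mumford classes $e_i$ with $i\ge3$ vanish rationally by Bott's theorem \cite{Mor87}.

The second application says that one part of Bott's theorem does survive.
The transverse measure defines a class $u\in H^n(B\Gamma_n;\RR^w)$, where $\RR^w$ denotes real coefficients twisted by the orientation.
For smooth foliations $u^2=0$, because $u$ is represented by a transverse volume form.
For topological foliations there is no such form.

\begin{thm}[Topological Bott vanishing]\label{Thm:Bott}
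We have $u^2=0$ in $H^4(B\Gamma_2;\RR)$.
\end{thm}

\begin{cor}\label{Cor:Tsuboi}
Let $\Lambda$ be any group.
\begin{enumerate}
\item If $\Lambda$ acts on the closed disk by homeomorphisms preserving orientation and area, then the Euler class of the boundary action vanishes in $H^2(\Lambda;\RR)$.
\item If $\Lambda$ acts on $S^2$ by homeomorphisms preserving orientation and area, then the first Pontryagin class of the action vanishes in $H^4(\Lambda;\RR)$.
\end{enumerate}
\end{cor}

Part (1) extends Theorem~\ref{Thm:Tsuboi} to homeomorphisms.
Part (2) shows that the assumption $\partial M\ne\varnothing$ in Theorem~\ref{Thm:split} is needed.

The usual proofs of the Mather--Thurston theorem compress a manifold into a smaller copy of itself, and a finite measure forbids this.
The key step of our proof is that the compression is still possible in homology.

\begin{thm}[Independence of the total mass]\label{Thm:mass}
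Let $M'$ be obtained from $M$ by removing a collar of one boundary component, with $\mu(\partial M')=0$.
Then $\Bbar G(M')\to\Bbar G(M)$ is an isomorphism on integral homology.
\end{thm}

We prove this with a complex of disjoint \emph{fingers} of small mass attached to the boundary.
In a continuous family there is always room for more fingers, by a theorem of Fathi.
Since disjointness is an open condition, a continuous family can then be replaced by a simplicial one.

The closest earlier result is due to Edtmair and Seyfaddini \cite{ES25}.
They proved that the abelianization of the group of Hamiltonian homeomorphisms of an open surface is independent of the surface, which contains Theorem~\ref{Thm:mass} for $H_1$ of the disk.
They used this to extend helicity to topological flows, and announced a study of helicity through Haefliger structures.
The idea of comparing discrete and continuous families is familiar from \cite{GRW18}.
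Our passage from Theorem~\ref{Thm:mass} to Theorem~\ref{Thm:MT} follows the strategy of Segal and McDuff, with Gromov's $h$-principle used as in Kupers \cite{Kup19}.
Theorem~\ref{Thm:split} uses a version of Mather's infinite repetition \cite{Mat71}, and Theorem~\ref{Thm:Bott} relies on \cite{CGHMSS}.

We do not compute $\pi_i(X_n)$ for $i\geq n+2$.
By Corollary~\ref{Cor:low}, $G^\delta(D^n)$ is acyclic if and only if $X_n$ is a $K(\RR,n)$, and we leave this open for $n\geq3$.

\subsection*{Organization}
Section~\ref{Sec:prelim} sets up foliated products and states the results that we quote.
We prove Theorem~\ref{Thm:mass} in Section~\ref{Sec:mass}, and Theorem~\ref{Thm:MT} in Section~\ref{Sec:cut}.
Sections~\ref{Sec:split} and~\ref{Sec:Bott} contain the two applications.
Appendix~\ref{App} collects three facts from homotopy theory.

\section{Preliminaries}\label{Sec:prelim}

We describe spaces by their families.
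Thus a \emph{space} is a presheaf on a category of parameter spaces $T$, and its homotopy type is that of its simplicial set of families over simplices; see Appendix~\ref{App}.
Homology has integer coefficients unless stated otherwise.

\subsection{Good measures and homeomorphism groups}
On a manifold $U$ without boundary, a good measure is only required to be locally finite.
We write $\cH(U)\supset G(U)$ for the groups of compactly supported homeomorphisms and measure-preserving homeomorphisms.
Families in these groups have support in a fixed compact set, locally in the parameter.
For compact $M$ we have $\cH(M)=\cH(\Int M)$.
Let $\cH_0$ be the identity component of $\cH$, and $G_0^\delta=G^\delta\cap\cH_0$.

\begin{thm}[Oxtoby--Ulam \cite{OU41}; see \cite{Fat80}]\label{Thm:OU}
Two good measures of equal total mass on a compact connected manifold differ by a homeomorphism isotopic to the identity relative to the boundary.
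\end{thm}

\begin{thm}[Fathi \cite{Fat80}]\label{Thm:Fathi}
For a compact manifold with a good measure, the group of measure-preserving homeomorphisms fixing the boundary is weakly equivalent, by inclusion, to the group of all homeomorphisms fixing the boundary.
For $n\ge3$, the group $G^\delta(D^n)$ is perfect.
\end{thm}

Exhausting $\Int M$ by compact submanifolds with null boundary, we see that $G(M)\to\cH(M)$ is a weak equivalence.

\begin{thm}[Edwards--Kirby \cite{EK71}]\label{Thm:EK}
Let $O$ be an open neighborhood of a compact set $K$ in a manifold $V$.
For embeddings $j\colon O\to V$ close to the inclusion there are homeomorphisms $\hat\jmath\in\cH(O)$ that depend continuously on $j$ and agree with $j$ on a fixed neighborhood of $K$.
If $j$ is the inclusion, then $\hat\jmath$ is the identity.
\end{thm}

\subsection{Measured foliated products}
Let $V$ be an $n$-manifold without boundary.
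A \emph{measured foliation} of $T\times V$ is a maximal atlas of continuous maps $f\colon O\to\RR^n$, with $O\subset T\times V$ open, such that
\begin{itemize}
\item each map $(t,x)\mapsto(t,f(t,x))$ is an open embedding;
\item any two charts differ locally by a homeomorphism between open subsets of $\RR^n$ that preserves Lebesgue measure.
\end{itemize}
These are the $T$-families of a space $\cF(V)$.
By Theorem~\ref{Thm:OU} applied to small balls, a point of $\cF(V)$ is the same as a good measure on $V$.
A family thus gives a good measure $\mu_t$ for every $t\in T$.

Given $t_0\in T$ and a compact set $K\subset V$, the maps $f_t^{-1}f_{t_0}$ fit together for $t$ near $t_0$.
They form a continuous family of embeddings of a neighborhood of $K$ into $V$, carrying $\mu_{t_0}$ to $\mu_t$.
We call it the \emph{holonomy}.

For compact $A\subset V$, let $\cF(A)$ be the space whose families are germs of measured foliations along $T\times A$.
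Given $B\subset A$ and a good measure near $B$, let $\cF(A;B)$ consist of the families that agree near $T\times B$ with the constant family.
We regard $M$ as a subset of a slightly larger open manifold, to which we extend $\mu$.

\begin{lem}\label{Lem:model}
The space $\cF(M;\partial M)$ is the disjoint union of the subspaces $\cF_v(M;\partial M)$, $v>0$, on which $M$ has mass $v$.
For $v=\mu(M)$ we have $\cF_v(M;\partial M)\simeq\Bbar G(M)$, equivariantly for $\cH(M)$.
\end{lem}

\begin{proof}
The holonomy of a family is a family in $\cH(M)$, so the mass is locally constant.
By Theorem~\ref{Thm:OU}, a family of mass $\mu(M)$ is locally the image of the constant family $\mu$ under a family in $\cH(M)$.
The germ of the latter family is unique up to right multiplication by a constant element of $G(M)$.
By Lemma~\ref{Lem:stalk}, $\cF_v(M;\partial M)$ is therefore equivalent to the homotopy quotient $\cH(M)\hq G^\delta(M)$, which is $\Bbar G(M)$.
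\end{proof}

Every component of $\cH(M)$ meets $G(M)$.
Hence $\Bbar G(M)$ is connected, and it is also the homotopy fibre of $BG_0^\delta(M)\to B\cH_0(M)$.

\subsection{Scanning and Gromov's theorem}
A $T$-family in $\cF^\flat(V)$ is a germ, along the set of points $(t,x,x)$, of a measured foliation of $(T\times V)\times V$.
Pulling back along $T\times V\to T$ defines the \emph{scanning map} $\cF\to\cF^\flat$.
A family in $\cF(\{0\})$, for $0\in\RR^n$, is a $\Gamma_n$-structure with trivialized normal microbundle.
So we may take
\[
X_n=\cF(\{0\}),\qquad B\Gamma_n=X_n\hq\Top(n),
\]
where $\Top(n)$ is the group of homeomorphisms of $(\RR^n,0)$; see \cite{Hae71}.
Then $\cF^\flat$ is the sheaf of sections of the $X_n$-bundle associated with the tangent microbundle.
Its restriction maps to subpolyhedra are fibrations.
With Lemma~\ref{Lem:model}, this defines the map in Theorem~\ref{Thm:MT}.

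Recall that $\cF$ is \emph{microflexible} if the following holds for compact sets $K'\subset K$ and compact polyhedra $P$.
A $P$-family near $K$, together with a homotopy of its restriction near $K'$, extends near $K$ over $P\times[0,\varepsilon]$ for some $\varepsilon>0$.
This property holds here.
Indeed, for a short time the given homotopy is obtained by pushing the initial family forward by holonomy.
We extend the holonomy to ambient homeomorphisms by Theorem~\ref{Thm:EK}, and push forward by these.

\begin{thm}[Gromov {\cite[\S2.2.1--2.2.2]{Gro86}}]\label{Thm:Gromov}
Let $\cF$ be a microflexible $\Diff(V)$-invariant continuous sheaf on a smooth manifold $V$.
Let $L\subset K\subset V$ be compact piecewise smooth polyhedra of positive codimension.
Then $\cF(K)\to\cF(L)$ is a Serre fibration, and $\cF(K)\to\cF^\flat(K)$ is a weak equivalence.
In particular, $\cF(K;L)\simeq\cF^\flat(K;L)$.
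\end{thm}

\begin{lem}\label{Lem:open}
\begin{enumerate}
\item The space $X_n$ is $(n-1)$-connected.
\item If $N$ is a component of $\partial M$ and $\partial'=\partial M\setminus N$, then $\cF(M;\partial')\to\cF^\flat(M;\partial')$ is a weak equivalence.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Let $i<n$, $K=D^i\subset\RR^n$ and $L=\partial D^i$.
By Theorem~\ref{Thm:Gromov}, $\Omega^iX_n\simeq\cF(K;L)$.
A point of this space is a good measure near $K$ that is Lebesgue measure near $L$.
Extend its germ to a good measure $\nu$ on $\RR^n$ that is Lebesgue measure outside a large ball and gives this ball its Lebesgue mass.
Since $\RR^n\setminus L$ is connected, Theorem~\ref{Thm:OU} gives a path in $\cH(\RR^n\setminus L)$ from the identity to a map carrying Lebesgue measure to $\nu$.
So $\cF(K;L)$ is connected.

(2) Remove a collar of $N$, and collapse all top-dimensional simplices of a triangulation, starting from that side.
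This leaves a polyhedron $K\supset\partial'$ of positive codimension with $M\setminus K\cong N\times[0,1)$.
We can compress $M$ into any neighborhood of $K$ by an isotopy of embeddings that is fixed near $K$.
Hence restriction from $M$ to $K$ is a weak equivalence for both $\cF$ and $\cF^\flat$, and Theorem~\ref{Thm:Gromov} applies.
\end{proof}

\subsection{The measure class}\label{Sec:u}
Consider an \'etale groupoid $\Gamma$ whose objects form an $n$-manifold $V$, and an invariant locally finite measure $\nu$, not necessarily good.
The sheaf $\cC$ of continuous functions is soft, and $\nu$ is an invariant section of its Verdier dual $\cC^\vee\colon U\mapsto\operatorname{Hom}(C_c(U),\RR)$.
Dualizing $\RR\to\cC$ gives a morphism $\cC^\vee\to\RR^w[n]$ in the equivariant derived category.
The image of $\nu$ is the Ruelle--Sullivan class
\[
u_\nu\in H^n(B\Gamma;\RR^w).
\]
It is linear in $\nu$ and natural under \'etale morphisms.
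In particular, it vanishes over an invariant open set of measure zero.
In the smooth case it is the class of the transverse volume form.
On compactly supported signed measures, the same morphism is the total mass, with values in $H^n_c(V;\RR^w)=\RR$ for connected $V$.
We write $u$ for the class of Lebesgue measure on $B\Gamma_n$.

\section{Independence of the total mass}\label{Sec:mass}

In this section, we prove Theorem~\ref{Thm:mass}.
Let $N$ be the boundary component in question.
Take a longer collar with null inner boundary, and apply Theorem~\ref{Thm:OU} to the two parts into which $\partial M'$ divides it.
We may then assume that the collar is $N\times[0,b]$, with $N=N\times\{0\}$, that $\mu=dx\,dt$ on it for a smooth probability measure $dx$ on $N$, and that $M'=M\setminus\{t<a\}$ with $a<b$.

For a continuous function $\varphi\colon N\to[0,b)$, put
\[
U_\varphi=\Int M\setminus\{(x,t):t\le\varphi(x)\},\qquad \Lambda_\varphi=G_0^\delta(U_\varphi).
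\]
Sliding points along the collar lines gives an isotopy of embeddings from the identity of $U_0$ to a homeomorphism $U_0\to U_\varphi$.
It can be taken to map $U_\varphi$ into itself, and to be fixed outside the collar and on any given compact subset of $U_\varphi$.
Hence $\cH(U_\varphi)\to\cH(U_0)$ is a weak equivalence.
By Theorem~\ref{Thm:Fathi},
\begin{equation}\label{eq:we}
G(U_\varphi)\to G(U_\psi)\quad\text{is a weak equivalence whenever }\varphi\ge\psi.
\end{equation}
In particular, $\Lambda_\varphi$ consists of all elements of $\Lambda_0$ with support in $U_\varphi$.

\subsection{Comparison maps}

\begin{lem}\label{Lem:compare}
Whenever $\int\varphi\geq\int\psi$, there is a canonical homomorphism $H_*(\Lambda_\varphi)\to H_*(\Lambda_\psi)$.
These homomorphisms are compatible with composition, and are induced by the inclusion when $\varphi\ge\psi$.
\end{lem}

\begin{proof}
Every chain of $\Lambda_\varphi$ is supported in a set $C=\Int M\setminus\{t<\varphi+\varepsilon\}$ with $\varepsilon>0$ small.
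Call $g\in\Lambda_0$ \emph{suitable} if it is supported in $\{t<b\}$ and $g(C)\subset U_\psi$.

Suitable elements exist.
Choose $\psi'$ with $\psi<\psi'<b$ and $\int\psi'=\int(\varphi+\varepsilon)$, and slide the graph of $\varphi+\varepsilon$ onto the graph of $\psi'$.
Corresponding parts of the collar on each side of the graphs have equal mass.
So Theorem~\ref{Thm:OU} corrects this homeomorphism to a suitable one.

Conjugation by a suitable element carries the chain into $\Lambda_\psi$.
Let $g$ and $g'$ be suitable.
Choose a homeomorphism $c\colon U_0\to U_\psi$ that is the identity on $g(C)\cup g'(C)$.
Then $h=cg'g^{-1}c^{-1}$ lies in $\cH_0(U_\psi)$, and $hg=g'$ on $C$.
The measure $h_*\mu$ equals $\mu$ on $g'(C)$ and outside a compact set.
The remaining region
\[
U_\psi\setminus\Int g'(C)=cg'(\{0<t\le\varphi+\varepsilon\})
\]
is a connected manifold with null boundary.
Applying Theorem~\ref{Thm:OU} to a large compact part of it, we may assume that $h\in\Lambda_\psi$.
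Inner automorphisms act trivially on homology, so $g$ and $g'$ give the same map.

An element suitable for $C$ is suitable for any smaller $C$, so the homomorphism is well defined.
A product of suitable elements is suitable, and the identity is suitable when $\varphi\geq\psi$.
This gives the last two assertions.
\end{proof}

We may therefore write $H_k(r)$ for $H_k(\Lambda_\varphi)$ when $\int\varphi=r$.
There are canonical maps $H_k(r')\to H_k(r)$ for $0\le r\le r'<b$.

\subsection{The complex of fingers}
Fix $k\geq0$ and $r\in[0,b)$, and put $\ell=(k+2)^2$.
For small $c>0$, choose continuous functions $\varphi_1,\dots,\varphi_\ell\geq0$ on $N$ with disjoint supports, with $\int\varphi_i=c$ and with $r+\varphi_i<b$.
Put
\[
D_i=\{(x,t): r<t\le r+\varphi_i(x)\}\subset U_r.
\]
A \emph{finger of type $i$} is the germ along $D_i$ of an element $g\in\Lambda_r$.
We denote it by $(i,g)$, and call $g(D_i)$ its image.
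Let $\cK$ be the simplicial complex whose simplices are the sets of fingers with pairwise disjoint images.
Two fingers of the same type always meet, because elements of $\Lambda_r$ have compact support.
For $I\subset\{1,\dots,\ell\}$, put $\varphi_I=r+\sum_{i\in I}\varphi_i$.

\begin{lem}\label{Lem:trans}
The group $\Lambda_r$ acts transitively on the simplices whose set of types is $I$.
The stabilizer of the simplex $\{(i,\mathrm{id})\}_{i\in I}$ is $\Lambda_{\varphi_I}$.
\end{lem}

\begin{proof}
The stabilizer consists of the elements that are the identity near each $D_i$, $i\in I$, so it is $\Lambda_{\varphi_I}$.

Let $\{(i,g_i)\}_{i\in I}$ be a simplex.
Enlarge each $\varphi_i$ slightly to obtain a closed neighborhood $D_i'$ of $D_i$ in $U_r$ of the same form.
Choose slightly larger open neighborhoods $O_i$ of $D_i'$, again unions of collar segments starting at $t=r$.
We can arrange that the $O_i$ are disjoint and that the $g_i(O_i)$ are disjoint.
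Put $D'=\bigcup D_i'$ and $O=\bigcup O_i$.
The $g_i$ define one measure-preserving open embedding $e\colon O\to U_r$, which is the identity on $O\cap\{t<r+\varepsilon\}$ for some $\varepsilon>0$.

Let $\rho\in\cH_0(O)$ slide $D'$ into $\{t<r+\varepsilon\}$.
Extend $\rho$ and $e\rho^{-1}e^{-1}$ by the identity.
Then
\[
h=(e\rho^{-1}e^{-1})\circ\rho\in\cH_0(U_r)
\]
agrees with $e$ on $D'$.
The measure $h^{-1}_*\mu$ equals $\mu$ on $D'$ and outside a compact set, and $U_r\setminus\Int D'$ is a connected manifold with null boundary.
By Theorem~\ref{Thm:OU}, we can modify $h$ outside $D'$ so that it lies in $\Lambda_r$.
It then carries the standard simplex to the given one.
\end{proof}

\begin{lem}\label{Lem:conn}
The complex $\cK$ is $k$-connected.
\end{lem}

\begin{proof}
Let $f\colon S\to\cK$ be a simplicial map from a triangulated sphere of dimension at most $k$, and let $B$ be the ball bounded by $S$.

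For a simplex $\tau$ of $S$, let $P_\tau\subset G(U_r)$ be the space of elements that have the germ $f(v)$ for every vertex $v$ of $\tau$.
By Lemma~\ref{Lem:trans}, it is a coset of some $G(U_{\varphi_I})$.
By \eqref{eq:we}, the inclusion $P_\tau\to G(U_r)$ is a weak equivalence.
Let $\tau^*$ be the dual cell of $\tau$.
It consists of the points whose barycentric coordinates attain their maximum at every vertex of $\tau$.
Its boundary is the union of the cells $\sigma^*$ with $\sigma\supsetneq\tau$, and for these we have $P_\sigma\subset P_\tau$.
By induction on the dimension of the dual cells, we can homotope the constant map $S\to\{\mathrm{id}\}\subset G(U_r)$ to a map sending every $\tau^*$ into $P_\tau$.
This gives a continuous family $(h_s)_{s\in B}$ of elements of $\Lambda_r$ such that
\begin{equation}\label{eq:label}
f(v)=(i(v),h_s)\qquad\text{for all }s\in v^*,
\end{equation}
where $i(v)$ is the type of $f(v)$.

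By compactness, there is $\eta>0$ such that $h_s(D_i)\cap h_{s'}(D_j)=\varnothing$ whenever $i\ne j$ and $d(s,s')<\eta$.
Decreasing $\eta$, we may also assume that if several cells $v^*$ meet a set of diameter less than $\eta$, then the corresponding vertices $v$ span a simplex of $S$.
Take a triangulation of $B$ of mesh less than $\eta/2$ that subdivides $S$, and pass to its barycentric subdivision.
Its vertices have at most $k+2$ colors, and adjacent vertices have different colors.
Divide the $\ell$ types into $k+2$ blocks of size $k+2$, one for each color.

For a vertex $s\in S$ of this triangulation, choose $v$ with $s\in v^*$ and label $s$ by $f(v)$.
The assignment $s\mapsto v$ is a simplicial approximation of the identity, so the labels define a map $S\to\cK$ homotopic to $f$.
For an interior vertex $s$, the labels of the adjacent boundary vertices have at most $k+1$ types.
Choose a different type $i$ in the block of the color of $s$, and label $s$ by $(i,h_s)$.

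Two adjacent boundary vertices have equal or disjoint labels.
Any other two adjacent vertices have labels of different types, which are disjoint by \eqref{eq:label} and the choice of $\eta$.
So the labels define a simplicial map $B\to\cK$.
\end{proof}

\subsection{Proof of Theorem~\ref{Thm:mass}}
We show by induction on $k$ that all the maps $H_k(r')\to H_k(r)$ are isomorphisms.
This is clear for $k=0$.

By Lemma~\ref{Lem:conn}, $H_k(\cK\hq\Lambda_r)=H_k(r)$.
By Lemmas~\ref{Lem:compare} and~\ref{Lem:trans}, the spectral sequence of the action has
\[
E^1_{p,q}=\bigoplus_{|I|=p+1}H_q\bigl(r+(p+1)c\bigr),
\]
and $d^1$ is the alternating sum of canonical maps.
For $q<k$, these maps are isomorphisms by induction.
The $q$-th row is then the chain complex of a simplex with constant coefficients, so $E^2_{p,q}=0$ for $p>0$.
It follows that
\begin{equation}\label{eq:exact}
\bigoplus_{i<j}H_k(r+2c)\longrightarrow\bigoplus_iH_k(r+c)\longrightarrow H_k(r)\longrightarrow0
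\end{equation}
is exact.
All summands in the middle map to $H_k(r)$ by the same canonical map, so $H_k(r+c)\to H_k(r)$ is surjective.
Applying this with $r+c$ in place of $r$, we see that $H_k(r+2c)\to H_k(r+c)$ is surjective too.
Hence the first map in \eqref{eq:exact} identifies the summands in the middle with each other, and its cokernel is $H_k(r+c)$.
So $H_k(r+c)\cong H_k(r)$.
This holds for all sufficiently small $c$, uniformly for $r$ in a compact subset of $[0,b)$.
Finitely many steps complete the induction.

Thus $BG_0^\delta(M')\to BG_0^\delta(M)$ is a homology isomorphism.
It covers the weak equivalence $B\cH_0(M')\to B\cH_0(M)$ of simply connected spaces.
The first non-zero relative homology group of the fibres would survive in the relative Serre spectral sequence.
So $\Bbar G(M')\to\Bbar G(M)$ is a homology isomorphism.
\qed

\section{Cutting along invariant hypersurfaces}\label{Sec:cut}

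In this section, we prove Theorem~\ref{Thm:MT}.
We study a restriction map $Y\to Z=\cF(A)$ in two situations.
\begin{itemize}
\item[(a)] The set $A=N$ is a boundary component, $\partial'=\partial M\setminus N$, and $Y=\cF(M;\partial')$.
We let $E=N\times(0,1)$ be an open collar.
\item[(b)] The set $A$ is an interior point, and $Y=\cF_v(M;\partial M)$ with $v=\mu(M)$.
We let $E=N\times(0,1)$ be a punctured ball around $A$, with $N=S^{n-1}$.
\end{itemize}
In both cases $N\times\{r\}$ approaches $A$ as $r\to0$.

\subsection{Resolutions}
A \emph{$p$-flag} over $T$ is a tuple of continuous maps $S_0,\dots,S_p\colon T\times N\to E$ with the following property.
For each $t$ there are $h\in\cH(E)$ and $r_0>\dots>r_p$ such that $S_i(t,x)=h(x,r_i)$.
The hypersurface $S_0(t,N)$ divides $M$ into two compact parts.
Let $R_t$ be the part containing $A$, and $W_t$ the other one.
A flag is \emph{adapted} to a measured foliation if the $S_i$ move by holonomy as $t$ varies, and each $S_i(t,N)$ is $\mu_t$-null.

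Let $Y_p$ be the space whose families are families in $Y$ together with an adapted $p$-flag.
A family in $Z_p$ is a $p$-flag together with a germ of a measured foliation along $\bigcup_t\{t\}\times R_t$ to which it is adapted.
In case (b), we also require $\mu_t(R_t)<v$.
Forgetting hypersurfaces and restricting germs gives a map of semi-simplicial spaces $Y_\bullet\to Z_\bullet$ over $Y\to Z$.

\begin{lem}\label{Lem:res}
The maps $\|Y_\bullet\|\to Y$ and $\|Z_\bullet\|\to Z$ are weak equivalences.
\end{lem}

\begin{proof}
We use Lemma~\ref{Lem:stalk}.
Fix the germ at $t_0\in T$ of a family in $Y$ or in $Z$.
Consider a finite subcomplex, possibly empty, of the semi-simplicial set of germs lying over it.
All the foliations that occur agree near $\{t_0\}\times A$.
Choose $r$ so small that they agree near the whole region between $N\times\{r\}$ and $A$, and that this region avoids the supports of the homeomorphisms defining the flags at $t_0$.
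We can also arrange that $N\times\{r\}$ is $\mu_{t_0}$-null.
In case (b) the region has mass less than $v$ for small $r$, since $\mu_{t_0}$ has no atoms.

Move $N\times\{r\}$ by holonomy, and append it to each of the flags as the last hypersurface.
By Theorem~\ref{Thm:EK}, the enlarged tuples are flags for $t$ near $t_0$.
They form a cone on the given subcomplex.
So the semi-simplicial set of germs is contractible.
\end{proof}

\begin{lem}\label{Lem:fibre}
Consider a point of $Z_p$, with corresponding parts $R$ and $W$ of $M$.
The homotopy fibre of $Y_p\to Z_p$ over it is $\cF(W;\partial W)$ in case {\rm(a)}.
In case {\rm(b)} it is $\cF_{v-m}(W;\partial W)$, where $m$ is the mass of $R$.
Each face map sends every component of this fibre to a component of the next fibre by a homology isomorphism.
\end{lem}

\begin{proof}
The spaces listed are the strict fibres, with the boundary condition along $S_0$ supplied by the point of $Z_p$.
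Given a family in $Z_p$ and a parameter $t_0$, extend the holonomy near $S_0(t_0,N)$ to a family $h_t\in\cH(E)$ by Theorem~\ref{Thm:EK}.
Then $h_t$ carries $W_{t_0}$ to $W_t$, and it carries the constant foliation near $S_0$ to the given one.
So $Y_p\to Z_p$ is locally trivial, and Lemma~\ref{Lem:loctriv} identifies the homotopy fibres.

The face maps $d_i$ with $i>0$ are the identity on fibres.
The face map $d_0$ attaches to $W$ the collar between $S_0$ and $S_1$, with its given measure.
The last assertion follows from Lemma~\ref{Lem:model} and Theorem~\ref{Thm:mass}.
\end{proof}

\subsection{Manifolds with two boundary components}

\begin{prop}\label{Prop:two}
Theorem~\ref{Thm:MT} holds if $\partial M$ has at least two components.
\end{prop}

\begin{proof}
We use case (a).
Attach longer and longer collars to one component of $\partial'$.
This gives $M=M^0\subset M^1\subset\cdots$, and we extend $\mu$ so that $\mu(M^j)\to\infty$.
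A superscript $\infty$ denotes the direct limit over $j$, where foliations are extended by the constant family.

The components of $\cF(M^\infty;\partial)$ are indexed by the \emph{excess mass} over $\mu$, which now takes all real values.
The same is true for the fibres of $Y^\infty_p\to Z_p$, and a face map translates this index.
By Lemma~\ref{Lem:fibre}, the face maps are therefore homology isomorphisms on the whole fibres.
Fix a hypersurface $S_0=N\times\{r\}$ that is $\mu$-null.
By Lemmas~\ref{Lem:res} and~\ref{Lem:MS}, the fibre of $Y_0^\infty\to Z_0$ over $(\mu,S_0)$ maps by a homology isomorphism to the homotopy fibre of $Y^\infty\to Z$.
This map factors through the strict fibre $\cF(M^\infty;\partial)$.
The first factor attaches a collar, so it is a homology isomorphism for the same reason as the face maps.
Hence
\[
\cF(M^\infty;\partial)\longrightarrow\operatorname{hofib}(Y^\infty\to Z)
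\]
is a homology isomorphism.

Scanning is a weak equivalence on $Y^\infty$ by Lemma~\ref{Lem:open}(2), and on $Z$ by Theorem~\ref{Thm:Gromov}.
So it identifies the homotopy fibre with $\cF^\flat(M^\infty;\partial)$, and
\begin{equation}\label{eq:stable}
\cF(M^\infty;\partial)\longrightarrow\cF^\flat(M^\infty;\partial)\simeq\cF^\flat(M;\partial M)
\end{equation}
is a homology isomorphism.
Finally, $\Bbar G(M)$ maps by a homology isomorphism to one component of the left-hand side, by Theorem~\ref{Thm:mass}.
\end{proof}

\subsection{Filling in a ball}

\begin{proof}[Proof of Theorem~\ref{Thm:MT}]
Let $W$ be obtained from $M$ by removing an open coordinate ball with null boundary.
By Proposition~\ref{Prop:two}, it suffices to show that the theorem for $W$ implies the theorem for $M$.

We use case (b), with $A$ the center of the ball.
The fibres in Lemma~\ref{Lem:fibre} are now connected.
By Lemmas~\ref{Lem:res} and~\ref{Lem:MS},
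\[
\Bbar G(W)\longrightarrow\operatorname{hofib}\bigl(\Bbar G(M)\to X_n\bigr)
\]
is a homology isomorphism.
The restriction $\cF^\flat(M;\partial M)\to\cF^\flat(A)\simeq X_n$ has homotopy fibre $\cF^\flat(W;\partial W)$.
By the theorem for $W$, scanning maps the first homotopy fibre, which is connected, by a homology isomorphism onto a component of the second.
The base $X_n$ is simply connected by Lemma~\ref{Lem:open}(1).
So this component is the whole fibre of one component of $\cF^\flat(M;\partial M)$, and the Serre spectral sequence completes the proof.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{Cor:low}]
The connectivity is Lemma~\ref{Lem:open}(1).
Let $M\subset\RR^n$ be a spherical shell.
By obstruction theory, the components of $\cF^\flat(M;\partial M)$ are classified by their difference class with the standard section, which lies in $H^n(M,\partial M;\pi_nX_n)=\pi_nX_n$.
By \eqref{eq:stable}, they also correspond bijectively to the values of the excess mass.
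By Section~\ref{Sec:u}, the value of $u$ on the difference class is the excess mass.
So $u\colon\pi_nX_n\to\RR$ is an isomorphism.

The group $\cH(D^n)$ is weakly contractible by the Alexander trick, so $\Bbar G(D^n)\simeq BG^\delta(D^n)$.
Also $\cF^\flat(D^n;\partial D^n)\simeq\Omega^nX_n$.
Thus Theorem~\ref{Thm:MT} gives the isomorphism on homology.
Finally, $\pi_{n+1}X_n=H_1(\Omega_0^nX_n)=H_1(G^\delta(D^n))$, which vanishes for $n\ge3$ by Theorem~\ref{Thm:Fathi}.
\end{proof}

\section{Scaling and the splitting theorem}\label{Sec:split}

Let $\kappa(x)=x/10$ on $\RR^n$.
Composing all charts with $\kappa$ multiplies the transverse measure by $10^{-n}$.
This defines a self-map $\lambda$ of $X_n$ that commutes with $\Top(n)$.
Since $X_n$ is simply connected, $\lambda$ acts on its homotopy groups and, up to homotopy, on $\Omega=\Omega^n_0X_n$.

\begin{prop}\label{Prop:scale}
The endomorphism $1-\lambda$ of $\pi_i(X_n)$ is invertible for every $i$.
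\end{prop}

\begin{proof}
On $\pi_n(X_n)=\RR$, the map $\lambda$ is multiplication by $10^{-n}$.
It remains to treat the homotopy groups of $\Omega$.

For a round ball $B\subset\RR^n$ with Lebesgue measure, let $m_B\colon BG^\delta(B)\to\Omega$ be the difference between the scanned section and the standard section.
Scanning is local and natural, so the following hold up to homotopy.
\begin{itemize}
\item The maps $m_B$ are compatible with inclusions of balls.
\item If $B_1,B_2\subset B$ are disjoint, then $m_B$ restricts to $m_{B_1}+m_{B_2}$ on the product of their groups.
\item If $\kappa_*$ denotes conjugation by $\kappa$, then $m_{\kappa B}\circ\kappa_*=\lambda\circ m_B$.
\end{itemize}
By Theorem~\ref{Thm:MT}, the suspension of $m_B$ is a weak equivalence.
Since $\Omega$ is a component of a loop space, composition with $m_B$ is a bijection
\begin{equation}\label{eq:bij}
[\Omega,\Omega]\longrightarrow[BG^\delta(B),\Omega].
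\end{equation}

Call $B$ \emph{wandering} if its closure avoids $0$ and the balls $\kappa^jB$, $j\ge0$, are disjoint.
For such a ball, put
\[
\Sigma_B(g)=\prod_{j\ge0}\kappa^jg\kappa^{-j},\qquad g\in G^\delta(B).
\]
The supports shrink to the origin, so $\Sigma_B$ is a homomorphism into $G^\delta(B')$ for a large ball $B'$.
By \eqref{eq:bij}, there is a unique class $\sigma_B\in[\Omega,\Omega]$ with $\sigma_B\circ m_B=m_{B'}\circ\Sigma_B$.
By uniqueness, $\sigma_B$ does not change when $B$ is replaced by a smaller ball.
Since $\RR^n\setminus\{0\}$ is connected and is covered by wandering balls, $\sigma=\sigma_B$ is independent of $B$.

Take $B$ of radius $1/2$ centered at a unit vector.
Then
\[
\Sigma_B(g)=g\cdot\Sigma_{\kappa B}(\kappa_*g)=g\cdot\kappa_*\Sigma_B(g).
\]
The second factor is supported in the ball of radius $1/5$ about $0$, which is disjoint from $B$.
The three properties above and \eqref{eq:bij} give
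\[
\sigma=1+\sigma\lambda=1+\lambda\sigma.
\]
So $\sigma$ is a two-sided inverse of $1-\lambda$ on $\pi_*(\Omega)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm:split}]
Let $X^\lambda$ be the space of pairs consisting of a point $x\in X_n$ and a path from $x$ to $\lambda x$.
The projection $X^\lambda\to X_n$ is $\Top(n)$-equivariant.
Its fibre is $\Omega X_n$, and its connecting homomorphism is $1-\lambda$ up to sign.
By Proposition~\ref{Prop:scale}, $X^\lambda$ is weakly contractible.
Therefore
\[
B\Top(n)\simeq X^\lambda\hq\Top(n)\longrightarrow X_n\hq\Top(n)=B\Gamma_n
\]
is a homotopy section.

Now suppose that $\partial M\ne\varnothing$, and remove a collar of the whole boundary to obtain $M'$.
Consider the $X^\lambda$-bundle over $M'$ associated with the tangent microbundle.
Let $\mathcal S$ be its space of sections with a fixed germ along $\partial M'$.
This is a weakly contractible $\cH(M')$-space.
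Project these sections to the $X_n$-bundle.
Since $X_n$ is $(n-1)$-connected, their common boundary germ extends over the collar to a section that is standard near $\partial M$.
A choice of extension gives an $\cH(M')$-equivariant map $\mathcal S\to\cF^\flat(M;\partial M)$.
We can change the extension by any element of $\pi_n(X_n)$ inside a ball.
By obstruction theory, we can thus arrange that the map lands in the component $\cF^\flat_\mu$ hit by $\Bbar G(M)$.

Since $\cH(M')\simeq\cH(M)$, passing to homotopy quotients gives a homotopy section of the second map in
\[
BG^\delta(M)\simeq\Bbar G(M)\hq\cH(M)\longrightarrow\cF^\flat_\mu\hq\cH(M)\longrightarrow B\cH(M).
\]
The first map is a homology isomorphism by Theorem~\ref{Thm:MT}, and hence an isomorphism on bordism.
This proves the theorem.
\end{proof}

\section{Bott vanishing and the Euler class}\label{Sec:Bott}

In this section $n=2$.
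Let $X_2^{\mathrm{sm}}$ be the analogue of $X_2$ for germs of area-preserving diffeomorphisms.
We use three known results.
\begin{itemize}
\item The space $X_2^{\mathrm{sm}}$ is simply connected, and the area class identifies its $\pi_2$ with $\RR$.
Scanning identifies its $\pi_3$ with the abelianization of the group of compactly supported area-preserving diffeomorphisms of $\RR^2$ (McDuff \cite{McD82,McD83a}).
\item For compactly supported area-preserving diffeomorphisms of an open disk, the kernel of the Calabi homomorphism is the commutator subgroup (Banyaga \cite{Ban78}).
\item The Calabi homomorphism extends to a homomorphism $G^\delta(D^2)\to\RR$ (Cristofaro-Gardiner, Humili\`ere, Mak, Seyfaddini and Smith \cite{CGHMSS}).
\end{itemize}

\begin{lem}\label{Lem:inj}
The map $X_2^{\mathrm{sm}}\to X_2$ is bijective on $\pi_2$ and injective on $\pi_3$.
\end{lem}

\begin{proof}
The measure class identifies both groups $\pi_2$ with $\RR$.
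An element of $\pi_3(X_2^{\mathrm{sm}})$ is obtained by scanning a diffeomorphism $g$ supported in some disk $D$.
Suppose that it vanishes in $\pi_3(X_2)$.
By Theorem~\ref{Thm:MT}, $g$ is then a product of commutators in $G^\delta(D)$.
Since the Calabi homomorphism extends to this group, it vanishes on $g$.
So $g$ is a product of commutators of area-preserving diffeomorphisms, and the element is zero.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm:Bott}]
By the transfer, it suffices to work on the orientation double cover $B$ of $B\Gamma_2$.
Let $B'$ be its smooth analogue.
Both spaces fibre over $BSO(2)$, with fibres $X_2$ and $X_2^{\mathrm{sm}}$.
So they are simply connected, and by Lemma~\ref{Lem:inj} the map $B'\to B$ is bijective on $\pi_2$ and injective on $\pi_3$.

Let $P=K(\pi_2B,2)$ be their common second Postnikov stage.
Whitehead's sequence
\[
H_4(B)\longrightarrow H_4(P)\longrightarrow\pi_3(B)
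\]
is exact and natural.
Since $\pi_3(B')\to\pi_3(B)$ is injective, $H_4(B')$ and $H_4(B)$ have the same image in $H_4(P)$.
Hence a class in $H^4(P;\RR)$ vanishes on $B$ if it vanishes on $B'$.
The class $u$ comes from $P$.
Its square vanishes on $B'$, where $u$ is represented by the transverse area form.
So $u^2=0$ on $B$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{Cor:Tsuboi}]
Let $\Lambda$ act on $S^2$ preserving the orientation, and let $\pi\colon S^2\hq\Lambda\to B\Lambda$ be the associated bundle.
Its structure group reduces to $SO(3)$.
So its vertical Euler class $e$ satisfies $\pi_!e=2$ and $e^2=\pi^*p_1$.
Let $\nu$ be an invariant probability measure.
By the Leray--Hirsch theorem, $u_\nu=e/2+\pi^*\beta$ for some $\beta\in H^2(\Lambda;\RR)$, and then $\pi_!(u_\nu^2)=2\beta$.
Therefore
\begin{equation}\label{eq:half}
u_\nu^2=0\quad\Longrightarrow\quad u_\nu=e/2.
\end{equation}
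If $\nu$ is good, then $u_\nu$ is pulled back from $B\Gamma_2$, so $u_\nu^2=0$ by Theorem~\ref{Thm:Bott}.
In that case $\pi^*p_1=4u_\nu^2=0$.
Since $\pi^*$ is injective, this proves (2).

For (1), double the disk to obtain an action on $S^2$.
Let $u_+$ and $u_-$ be the classes of the normalized areas of the upper and lower hemispheres.
Every positive linear combination of these two measures is good.
Hence $(u_++su_-)^2=0$ for all $s>0$, and so $u_+^2=0$.
By \eqref{eq:half}, $e=2u_+$.
Now restrict to the bundle of open lower hemispheres, whose total space is homotopy equivalent to $B\Lambda$.
There $u_+$ vanishes, while $e$ is, up to sign, the Euler class of the action on the boundary circle.
So this Euler class is zero in $H^2(\Lambda;\RR)$.
\end{proof}

\appendix
\section{Homotopy theory of families}\label{App}

Our parameter spaces are the open subsets of finite polyhedra, with all continuous maps and with the usual open covers.
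For a presheaf $A$ of sets or of simplicial sets, let $|A|$ be the realization of $q\mapsto A(\Delta^q)$.
This is what we mean by the homotopy type of $A$.
The functor $|\cdot|$ preserves finite products and homotopy colimits, and it sends the presheaf represented by $T$ to the weak homotopy type of $T$.
The \emph{stalk} of $A$ at $t\in T$ is the direct limit of $A(T')$ over the neighborhoods $T'$ of $t$.

\begin{lem}\label{Lem:stalk}
If $A\to A'$ is a weak equivalence on all stalks, then $|A|\to|A'|$ is a weak equivalence.
\end{lem}

\begin{proof}
The derived right adjoint of $|\cdot|$ sends a space $Q$ to the presheaf $T\mapsto\operatorname{Map}(T,Q)$.
This presheaf satisfies descent for hypercovers \cite{DI04}.
By \cite{DHS04}, maps into it therefore turn stalkwise weak equivalences into weak equivalences.
So $\operatorname{Map}(|A'|,Q)\to\operatorname{Map}(|A|,Q)$ is a weak equivalence for every $Q$.
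\end{proof}

Call a map $Y\to Z$ of presheaves of sets \emph{locally trivial} if, for every family $T\to Z$, the pullback $Y\times_ZT\to T$ is a product projection locally on $T$.

\begin{lem}\label{Lem:loctriv}
If $Y\to Z$ is locally trivial, then its fibres are weakly equivalent to the homotopy fibres of $|Y|\to|Z|$.
\end{lem}

\begin{proof}
We use the standard fact that a map of diagrams whose naturality squares are homotopy cartesian keeps its homotopy fibres on passing to homotopy colimits.
Apply it first to the \v Cech diagram of a trivializing cover of $T$.
With Lemma~\ref{Lem:stalk}, this proves the assertion for $Y\times_ZT\to T$.
In particular, each map $T'\to T$ over $Z$ gives a homotopy cartesian square.
Now $Z$ is the homotopy colimit of the $T$ over its category of families, and $Y$ is the homotopy colimit of the $Y\times_ZT$.
A second application of the same fact completes the proof.
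\end{proof}

\begin{lem}[McDuff--Segal \cite{MS76}; see also \cite{ERW19}]\label{Lem:MS}
Let $Y_\bullet\to Z_\bullet$ be a map of semi-simplicial spaces.
Suppose that all face maps induce homology isomorphisms on all homotopy fibres.
Then each homotopy fibre of $Y_0\to Z_0$ maps by a homology isomorphism to the corresponding homotopy fibre of $\|Y_\bullet\|\to\|Z_\bullet\|$.
\end{lem}

\end{document}
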